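\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bzero}{\mathbf 0}
\newcommand{\bphi}{\boldsymbol\phi}
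\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}

\begin{document}

\title[Arithmetic removal for forms]{An arithmetic removal lemma for forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The arithmetic removal lemma of Green (2005) concerns linear equations. We establish it for every non-singular form of higher degree in sufficiently many variables, five being enough for a diagonal quadratic form. A single small deletion serves for all right hand sides at once. For the zeros of a non-diagonal form, we obtain a doubly exponential bound. We deduce that the maximal density of a subset of $\{1,\ldots,N\}$ containing no zero of the form converges, and we find the exponential growth rate of the number of such subsets. This answers the higher-degree analogues of questions of Ruzsa and of Cameron and Erd\H os.
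\end{abstract}

\maketitle

\section{Introduction}

Ruzsa and Szemer\'edi \cite{RS1978} discovered that a graph with few triangles can be made triangle-free by deleting few edges. Green \cite{Gre2005} found an arithmetic counterpart. Suppose that $s \ge 3$, and that $A_1,\ldots,A_s$ are subsets of
\[
[N] = \{1,2,\ldots,N\}
\]
whose product contains $o(N^{s-1})$ solutions to a given linear equation in $s$ variables. Then every solution can be destroyed by deleting $o(N)$ elements from each set. Green conjectured the same for linear systems, and this was proved by Kr\'al', Serra and Vena \cite{KSV2012} and by Shapira \cite{Sha2010}.

Removal lemmas convert approximate information about solutions into exact information, which makes them a basic tool in the study of solution-free sets. Green \cite[Theorem 9.3]{Gre2005} used his to enumerate such sets, a problem raised by Cameron and Erd\H os \cite{CE1990}. Ruzsa \cite{Ruz1995} asked whether their maximal density converges, and Candela and Sisask \cite{CS2011} used removal to answer this question modulo primes.

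A good deal of the linear theory has now been carried over to diagonal equations of higher degree. Browning and Prendiville \cite{BP2017} proved a Roth-type theorem for five squares, and Chow, Lindqvist and Prendiville \cite{CLP2021} obtained Rado's criterion for squares and higher powers. To our knowledge, the removal problem has remained open, even for diagonal quadrics. Those works pass to one well-chosen arithmetic progression, thereby discarding most of the set. For removal we must keep almost all of the set, and account for every solution that it contains.

In this article, we solve the removal problem for all non-singular forms in sufficiently many variables.

\subsection{Removing the solutions to a polynomial equation}

Throughout, $F \in \Z[x_1,\ldots,x_s]$ is a form of degree $d \ge 2$ which is \emph{non-singular}, meaning that $\nabla F$ has no zero in $\C^s \setminus \{\bzero\}$. It is \emph{diagonal} if $F = a_1x_1^d + \cdots + a_sx_s^d$. We put $L = (d-1)2^d$, and assume that
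\begin{equation}\label{variables}
s \ge
\begin{cases}
\min\{2^d, d(d+1)\} + 1, &\text{if $F$ is diagonal},\\
160L^2, &\text{otherwise}.
\end{cases}
\end{equation}
Given $A_1,\ldots,A_s \subseteq [N]$ and $n \in \Z$, write
\[
r(n) = \#\{\bx \in A_1 \times \cdots \times A_s : F(\bx) = n\}.
\]
Our main result says that after a small deletion, every surviving value of $F$ is a popular one.

\begin{thm}\label{MainThm}
For every $\eps > 0$, there exists $\delta = \delta(F,\eps) > 0$ such that the following holds. If $N \in \N$ and $A_1,\ldots,A_s \subseteq [N]$, then there are subsets $A_i' \subseteq A_i$ with $|A_i \setminus A_i'| \le \eps N$ such that
\[
r(F(\bx)) \ge \delta N^{s-d} \qquad (\bx \in A_1' \times \cdots \times A_s').
\]
\end{thm}

The following is immediate.

\begin{cor}[Arithmetic removal]\label{removal}
Let $n \in \Z$. If $r(n) < \delta N^{s-d}$, then all solutions to $F(\bx) = n$ in $A_1 \times \cdots \times A_s$ can be destroyed by deleting at most $\eps N$ elements from each $A_i$.
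\end{cor}

Non-singularity cannot be weakened to the rank hypothesis that is customary in the circle method.

\begin{ex}
Let $s \ge 4$. The quadratic form $\sum_{i<s}(x_i - x_s)^2$ has rank $s-1$, and has only $N = o(N^{s-2})$ zeros in $[N]^s$. No two of them share a coordinate, so $N$ deletions are needed.
\end{ex}

For linear equations, the bounds for $1/\delta$ that come from \cite{Gre2005}, or from Fox's work on graph removal \cite{Fox2011}, are of tower type. A single mixed monomial allows us to do much better.

\begin{thm}\label{QuantThm}
Suppose that $F$ is not diagonal. Let $\eps$ be sufficiently small in terms of $F$, and let $N$ be sufficiently large in terms of $F$ and $\eps$. Then the case $n = 0$ of Corollary~\ref{removal} holds with
\[
\delta = 1/\exp\exp(\eps^{-4}).
\]
\end{thm}

\begin{remark}
Our proofs use compactness. They give no explicit value for $\delta$ in Theorem~\ref{MainThm}, nor for the threshold on $N$ in Theorem~\ref{QuantThm}. We have not optimised \eqref{variables}.
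\end{remark}

\subsection{Solution-free sets}

A set $A \subseteq \N$ is \emph{$F$-free} if $F$ has no zero in $A^s$. This may happen for reasons of size, or because of a congruence. For diagonal forms there is a third mechanism. For instance, whatever the value of $\theta$, the set
\[
\{x \in \N : \|\theta x^2 - 1/2\| < 1/10\}
\]
contains no solution to $x_1^2 + x_2^2 + x_3^2 + x_4^2 = x_5^2$. In Proposition~\ref{structure}, we show that these three mechanisms together account for all $F$-free sets, up to a small error. This leads to the following.

\begin{thm}\label{LimitThm}
There exists $\lambda = \lambda(F) \in [0,1]$ such that, as $N \to \infty$,
\begin{enumerate}[(i)]
\item the largest $F$-free subset of $[N]$ has $(\lambda + o(1))N$ elements;
\item the number of $F$-free subsets of $[N]$ is $2^{(\lambda + o(1))N}$.
\end{enumerate}
\end{thm}

The constant $\lambda$ is identified in \eqref{lambda}. We also obtain an analogue of a theorem of Frankl, Graham and R\"odl \cite{FGR1988}. It applies to each number of colours separately, so the equation need not be partition regular.

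\begin{cor}\label{Ramsey}
Let $k \in \N$, and suppose that $F$ has a monochromatic zero in every $k$-colouring of $\N$. If $N$ is large, then $F$ has $\gg_k N^{s-d}$ monochromatic zeros in every $k$-colouring of $[N]$.
\end{cor}

\subsection{Methods and organisation}

We require minor arc estimates that tolerate arbitrary bounded weights and lose no logarithms. For diagonal forms, these come from restriction theory \cite{Bou1989, HH2018}. For other forms, we adapt the mean value argument that Liu and Zhao \cite{LZ2023} developed for prime variables, drawing the final saving from a mixed monomial. This occupies \S\ref{S:Sums}.

In \S\ref{S:Reg}, we regularise the sets against the phases $e(\theta x^d)$, and express $r(n)$ as a density on a space with real, $p$-adic and torus-like coordinates. Regularity for polynomial phases, followed by a reduction to a compact group, is a technique of Chow, Prendiville and Vazquez \cite{CPV2026}. We need a version that describes the whole of $[N]$ and treats all $n$ together, so we prove one in an ultraproduct.

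The compact problem is solved in \S\ref{S:Compact}. As in Elek and Szegedy's proof of hypergraph removal \cite{ES2012}, we retain only Lebesgue density points. Two new difficulties arise: there are infinitely many places, and a coordinate function can have critical points on the hypersurface. We average out the large primes, and then deform a given solution at the remaining places, one at a time. For Theorem~\ref{QuantThm}, we replace the density theorem by a pigeonhole argument over scales, in the manner of Bourgain \cite{Bou1988}.

We return to the integers in \S\ref{S:Proof}.

\subsection*{Notation}

We use the Vinogradov and Bachmann--Landau symbols, and allow their implied constants to depend on $F$. We write $\T = \R/\Z$ and $e(\alpha) = e^{2\pi i\alpha}$, and $\|\alpha\|$ denotes the distance to the nearest integer. Integer variables under the averaging symbol $\E$ range over $[N]$, and $L^2$ norms are taken with respect to probability measures. A function is \emph{$1$-bounded} if its modulus is at most $1$. The letter $p$ always denotes a prime, and $\hat\Z = \prod_p \Z_p$.

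\section{Exponential sums with arbitrary weights}\label{S:Sums}

For $\alpha \in \T$, define the \emph{height}
\[
H(\alpha) = H_N(\alpha) = \min_{q \in \N} \max\{q, N^d\|q\alpha\|\}.
\]
Dirichlet's theorem gives $H(\alpha) \le N^{d/2}$. Summing over $q$, and then over dyadic ranges, we find that
\begin{equation}\label{arcs}
\meas\{\alpha : H(\alpha) \le Q\} \le 2Q^2N^{-d}, \qquad \int_\T H(\alpha)^{-3} \d\alpha \ll N^{-d}.
\end{equation}

For a form $G$ of degree $d$, let $\rk G$ be the codimension of the complex affine cone $\{\nabla G = \bzero\}$. This is positive if $G \ne 0$, and is at most the number of variables that occur in $G$. The affine dimension theorem gives $\rk(G_1 + G_2) \le \rk G_1 + \rk G_2$. If $G'$ is obtained from $G$ by setting $k$ variables equal to zero, then
\begin{equation}\label{restrict}
\rk G - 2k \le \rk G' \le \rk G.
\end{equation}
Indeed, the same cone results from imposing $k$ linear equations on $\{\nabla G = \bzero\}$ as from imposing $k$ homogeneous equations on $\{\nabla G' = \bzero\}$.

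\subsection{Pointwise bounds}

\begin{lem}[Weyl--Birch bound]\label{Weyl}
Let $G$ be an integral form of degree $d$ in $n$ variables, and let $g$ be a real polynomial of degree less than $d$. Then
\[
\E_{\bx}\, e(\alpha G(\bx) + g(\bx)) \ll_G H(\alpha)^{-\rk G/L}.
\]
\end{lem}

\begin{proof}
We may assume that $G \ne 0$. If $M \in \N$ and $\mathcal B \subseteq [M]^n$ is a product of intervals, then Birch's estimate \cite[\S\S2--3]{Bir1962} states that
\begin{equation}\label{Birch}
\sum_{\bx \in \mathcal B} e(\alpha G(\bx) + g(\bx)) \ll_{G,\eps} M^{n+\eps} H_M(\alpha)^{-2\rk G/L}.
\end{equation}
This is uniform in $g$ and $\mathcal B$, since both disappear in the course of Weyl differencing; see also \cite[\S3]{LZ2023}. Our task is to remove the factor $M^\eps$.

Write $H = H_N(\alpha)$. If $H \ge N^{1/5}$ then we take $M = N$, and if $H$ is bounded then there is nothing to prove. In the remaining case, write
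\[
\alpha = a/q + \beta, \qquad \gcd(a,q) = 1, \qquad H = \max\{q, q|\beta|N^d\}.
\]
Put $M = \lceil H^3 \rceil$, and choose an integer $D \equiv 1 \bmod q$ in $[N/M, 2N/M]$. Then $\alpha D^d = a/q + \beta D^d$ in $\T$. We claim that $H_M(\alpha D^d) \ge H$. For an integer $1 \le t < H$, we have
\[
t|\beta|D^d \le 2^dH^2M^{-d} \le 1/(2H).
\]
If $q \nmid t$, then $M^d\|t\alpha D^d\| \ge M^d/(2H) \ge H$. If $q \mid t$, then $t \ge q$ and $M^d\|t\alpha D^d\| \ge q|\beta|N^d$. This proves the claim.

Now split $[N]^n$ into residue classes modulo $D$. On each class, we apply \eqref{Birch} with $\alpha D^d$ in place of $\alpha$. The total is $O(N^nM^\eps H^{-2\rk G/L})$, which suffices.
\end{proof}

\begin{lem}[Bilinear bound]\label{bilinear}
Let $G(\by,\bz)$ and $g(\by,\bz)$ be as in Lemma~\ref{Weyl}, and put
\[
G^* = G(\by,\bz) - G(\by,\bzero) - G(\bzero,\bz).
\]
If $u$ and $v$ are $1$-bounded, then
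\[
\E_{\by,\bz}\, u(\by)v(\bz)e(\alpha G + g) \ll_G H(\alpha)^{-\rk G^*/(4L)}.
\]
\end{lem}

\begin{proof}
Two applications of Cauchy--Schwarz bound the fourth power of the modulus by an unweighted average, whose leading form is
\[
G(\by,\bz) - G(\by,\bz') - G(\by',\bz) + G(\by',\bz').
\]
Setting $\by'$ and $\bz'$ equal to zero recovers $G^*$. The result follows from \eqref{restrict} and Lemma~\ref{Weyl}.
\end{proof}

\subsection{Minor arcs}

The next lemma is a variant of \cite[Lemma 4.1]{LZ2023} without logarithmic losses.

\begin{lem}[Almost orthogonality]\label{orthogonal}
Let $0 < \theta < 1$. Let $G(\by,\bz)$ be an integral form of degree $d$ with $\rk G(\bzero,\bz) \ge 3L/\theta$, and let $g(\by,\bz)$ be an integral polynomial of lower degree. Let $u$ and $v$ be $1$-bounded, and put
\[
h_\alpha(\bz) = \E_{\by}\, u(\by)e(\alpha(G+g)(\by,\bz)).
\]
If $\|h_\alpha\|_2 \le \tau$ for all $\alpha$ in a measurable set $E \subseteq \T$, then
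\[
\int_E |\E_{\bz}\, v(\bz)h_\alpha(\bz)|^2 \d\alpha \ll_G \tau^{2-2\theta}N^{-d}.
\]
\end{lem}

\begin{proof}
As a polynomial in $\bz$, the phase $\alpha(G+g)(\by,\bz) - \beta(G+g)(\by',\bz)$ equals $(\alpha-\beta)G(\bzero,\bz)$ plus terms of lower degree. By Lemma~\ref{Weyl}, if $\alpha,\beta \in E$ then
\[
\langle h_\alpha, h_\beta\rangle \ll \min\{\tau^2, H(\alpha-\beta)^{-3/\theta}\} \le \tau^{2-2\theta}H(\alpha-\beta)^{-3}.
\]
Put $b(\alpha) = \E_{\bz}\, v(\bz)h_\alpha(\bz)$ and $J = \int_E |b|^2$. Then $J = \E_{\bz}\, v(\bz)\int_E \overline{b(\alpha)}h_\alpha(\bz) \d\alpha$, so Cauchy--Schwarz and \eqref{arcs} yield
\[
J^2 \le \int_E\int_E |b(\alpha)b(\beta)\langle h_\alpha,h_\beta\rangle| \d\alpha\d\beta \ll \tau^{2-2\theta}N^{-d}J. \qedhere
\]
\end{proof}

For $1$-bounded functions $f_1,\ldots,f_s$ on $[N]$, define
\[
S(\alpha) = \E_{\bx}\, f_1(x_1)\cdots f_s(x_s)e(\alpha F(\bx)).
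\]
Note that $S$ is $O(N^d)$-Lipschitz. For the rest of the article, we fix $c = 1/(2sL)$.

\begin{prop}\label{minor}
We have $\int_\T |S| \ll N^{-d}$, together with the following.
\begin{enumerate}[(i)]
\item If $F$ is not diagonal, or if some $f_i$ is identically $1$, then
\[
\int_{H(\alpha) \ge Q} |S(\alpha)| \d\alpha \ll Q^{-c}N^{-d} \qquad (Q \ge 1).
\]
\item If $F$ is diagonal and $\eta > 0$, then there are $O_\eta(1)$ intervals of length $N^{-d}$, outside which the integral of $|S|$ is at most $\eta N^{-d}$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Case 1: $F$ is diagonal.}
Put $\kappa = s - 1/2$. For $1$-bounded $f$, the average $S_f(\alpha) = \E_x f(x)e(\alpha x^d)$ satisfies
\begin{equation}\label{restriction}
\int_\T |S_f(\alpha)|^\kappa \d\alpha \ll N^{-d}.
\end{equation}
For $d = 2$, Bourgain \cite{Bou1989} proved this for all exponents exceeding $4$. For $d \ge 3$ and any exponent exceeding $2d$, Henriot and Hughes \cite[Theorem 1.1]{HH2018} proved it with the integral restricted to $\{|S_f| \ge N^{-\zeta}\}$, for some $\zeta = \zeta(d) > 0$. To treat the complement, put $t = \min\{2^d, d(d+1)\}$. As $t$ is even, orthogonality gives $\int|S_f|^t \le \int|S_1|^t$. This is $O_\eps(N^{\eps-d})$, by Hua's lemma \cite[Lemma 2.5]{Vau1997} or Vinogradov's mean value theorem \cite{BDG2016}. Since $t < \kappa$, we obtain \eqref{restriction}.

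We have $S(\alpha) = \prod_i S_{f_i}(a_i\alpha)$, with every $a_i$ non-zero. By H\"older's inequality,
\begin{equation}\label{fractional}
\int_\T |S(\alpha)|^{1-1/(2s)} \d\alpha \ll N^{-d}.
\end{equation}
In particular, $\int|S| \ll N^{-d}$. If some $f_i$ is identically $1$, then $S \ll H^{-1/L}$ by Lemma~\ref{Weyl}, and (i) follows.

For (ii), partition $\T$ into intervals of length $N^{-d}$, and let $0 < \tau < 1$. If $|S|$ reaches $\tau$ on one of these, then $|S| \ge \tau/2$ on a subinterval of length $\gg \tau N^{-d}$. By \eqref{fractional}, there are $O_\tau(1)$ such intervals, and the others contribute $O(\tau^{1/(2s)}N^{-d})$.

\smallskip
\textbf{Case 2: $F$ is not diagonal.}
It suffices to prove (i), since $H \ge 1$ everywhere. For $I \subseteq [s]$, let $F_I$ be the form obtained by setting $x_i = 0$ for all $i \notin I$. Partition $[s] = I_0 \cup I_1 \cup I_2$, where
\[
|I_0| = d, \qquad |I_1| = d + 22L,
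\]
and $F_{I_0}$ has a monomial involving at least two variables. Write $F_{I_1 \cup I_2} = F_{I_1} + F_{I_2} + F^*$. If $\rk F^* \ge 16L$, then fixing $\bx_{I_0}$ and applying Lemma~\ref{bilinear} gives $S \ll H^{-4}$, and \eqref{arcs} finishes the proof. Otherwise, subadditivity and \eqref{restrict} give
\[
\rk F_{I_1} \ge s - 2d - |I_2| - 16L = 6L, \qquad \rk F_{I_2} \ge s - 4d - 44L \ge 144L^2.
\]

Put $\sigma = 1/(16L) \ge c$ and $E = \{\alpha : Q \le H(\alpha) < 2Q\}$. We split $I_0$ so as to separate two variables of the mixed monomial. Lemma~\ref{bilinear} then shows that
\[
\E_{\bx_{I_0}}\, e(\alpha F(\bx))\prod_{i \in I_0} f_i(x_i) \ll Q^{-4\sigma} \qquad (\alpha \in E),
\]
uniformly in the other variables. Define
\[
h_\alpha(\bx_{I_2}) = \E_{\bx_{I_0},\bx_{I_1}}\, e(\alpha F(\bx))\prod_{i \in I_0 \cup I_1} f_i(x_i).
\]
For each $\bx_{I_2}$, we apply Lemma~\ref{orthogonal} with $\by = \bx_{I_0}$, $\bz = \bx_{I_1}$ and $\theta = 1/2$. Averaging over $\bx_{I_2}$ gives
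\[
\int_E \|h_\alpha\|_2^2 \d\alpha \ll Q^{-4\sigma}N^{-d}.
\]
Hence $E_\tau = \{\alpha \in E : \tau/2 < \|h_\alpha\|_2 \le \tau\}$ has measure $O(\tau^{-2}Q^{-4\sigma}N^{-d})$. We now apply Lemma~\ref{orthogonal} to $F$ itself, with $\bz = \bx_{I_2}$ and $\theta = \sigma/3$. By Cauchy--Schwarz,
\[
\int_{E_\tau}|S| \ll (\tau^{-2}Q^{-4\sigma})^{1/2}(\tau^{2-2\theta})^{1/2}N^{-d} = \tau^{-\sigma/3}Q^{-2\sigma}N^{-d}.
\]
The dyadic values $\tau \in [Q^{-3},1]$ contribute $O(Q^{-\sigma}N^{-d})$ in total. On the rest of $E$ we have $|S| \le \|h_\alpha\|_2 \le Q^{-3}$, and this part contributes $O(Q^{-1}N^{-d})$ by \eqref{arcs}. Summing over $Q, 2Q, 4Q, \ldots$ completes the proof.
\end{proof}

\section{Arithmetic regularity in the limit}\label{S:Reg}

Fix a non-principal ultrafilter on $\N$. We write ${}^*X$ for the ultrapower of $X$, and $\st$ for the standard part. In this section, $N \in {}^*\N$ is unbounded. By \L o\'s's theorem, the estimates of \S\ref{S:Sums} hold for internal weights.

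Let $\mu$ be the Loeb probability measure on $[N]$. We use two standard facts, for which see \cite[Chapter 1]{Cut2000}. First, any measurable set has internal subsets of measure arbitrarily close to its own. Second, any measurable function $[N] \to [0,1]$ agrees almost everywhere with the standard part of an internal function $[N] \to {}^*[0,1]$.

\subsection{The structured part}

The frequencies of bounded height form the subgroup
\[
\mathfrak M = \{\varrho + \beta N^{-d} : \varrho \in \Q/\Z, \ \beta \in {}^*\R \text{ bounded}\}
\]
of ${}^*\T$. It is divisible, and contains all elements of finite order. Therefore ${}^*\T = \mathfrak M \oplus \mathfrak V$, for some $\Q$-vector space $\mathfrak V$.

Let $\Gamma$ be a countable subspace of $\mathfrak V$, to be specified later. If $F$ is not diagonal, then we always take $\Gamma = \{0\}$. The dual group $\Omega = \mathrm{Hom}(\Gamma,\T)$ is compact and metrisable, and multiplication by a non-zero integer is an automorphism of it.

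A \emph{place} is a prime, or one of the symbols $\infty$ and $\diamond$. We put
\[
Z_\infty = [0,1], \quad Y_\infty = \R, \qquad Z_p = Y_p = \Z_p, \qquad Z_\diamond = Y_\diamond = \Omega.
\]
Let $\Phi_v : Z_v^s \to Y_v$ be given by $F$ if $v \ne \diamond$. Let $\Phi_\diamond(\bz) = \sum_i a_iz_i$ if $F$ is diagonal, and $\Phi_\diamond = 0$ otherwise. For a set $V$ of places, we write $Z_V$, $Y_V$ and $\Phi_V$ for the products over $v \in V$, and we omit the subscript when $V$ comprises all places. Each of these spaces carries a product of Lebesgue measure and Haar probability measures, which we denote by $m$.

An element $n \in {}^*\Z$ has a residue $\bar n \in \hat\Z$, and determines a point $\omega(n) \in \Omega$, namely $\gamma \mapsto \st(n\gamma)$. For $x \in [N]$ and $n = O(N^d)$, define
\[
\pi(x) = (\st(x/N), \bar x, \omega(x^d)) \in Z, \qquad \varpi(n) = (\st(n/N^d), \bar n, \omega(n)) \in Y.
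\]
For every $\bx \in [N]^s$, we then have the identity
\begin{equation}\label{exact}
\Phi(\pi(x_1),\ldots,\pi(x_s)) = \varpi(F(\bx)).
\end{equation}

\begin{lem}[Equidistribution]\label{equi}
The map $\pi$ is measurable, and pushes $\mu$ forward to $m$.
\end{lem}

\begin{proof}
The real coordinate and the characters of $\hat\Z \times \Omega$ pull back to standard parts of internal functions, so $\pi$ is measurable. It remains to show that
\[
\E_x\, e(hx/N + \varrho x + \gamma x^d)
\]
is infinitesimal for all non-zero $(h,\varrho,\gamma) \in \Z \times \Q/\Z \times \Gamma$. If $\gamma \ne 0$, then $H(\gamma)$ is unbounded and Lemma~\ref{Weyl} applies. If $\gamma = 0$, then we sum a geometric progression.
\end{proof}

Let $f : [N] \to {}^*[0,1]$ be internal. By the Radon--Nikodym theorem, there is a Borel function $\phi : Z \to [0,1]$ such that
\begin{equation}\label{structured}
\int_B \phi \d m = \int_{\pi^{-1}(B)} \st f \d\mu
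\end{equation}
for all Borel sets $B$. We call $\phi$ the \emph{structured part} of $f$. Every Borel function $\phi : Z \to [0,1]$ arises in this way, as we see by lifting $\phi \circ \pi$.

\subsection{Counting solutions}

The characters of $Y$ are indexed by $\xi = (\beta,\varrho,\gamma) \in \R \times \Q/\Z \times \Gamma$, and the dual measure is the product of Lebesgue and counting measures. For a tuple $\bphi$ of Borel functions $\phi_1,\ldots,\phi_s : Z \to [0,1]$, put
\[
\hat R(\bphi;\xi) = \int_{Z^s} \phi_1(z_1)\cdots\phi_s(z_s)\,\xi(\Phi(\bz)) \d\bz.
\]
For $Q \ge 1$, define
\[
\mathfrak m(Q) = \{(\beta, a/q, 0) : \gcd(a,q) = 1, \ q\max\{1,|\beta|\} > Q\}.
\]

\begin{lem}[Continuous densities]\label{density}
The pushforward of $\prod_i \phi_i(z_i)\d\bz$ under $\Phi$ has a continuous density $R(\bphi;\cdot)$ on $Y$. If $F$ is not diagonal, or if some $\phi_i$ is identically $1$, then
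\begin{equation}\label{tail}
\int_{\mathfrak m(Q)} |\hat R(\bphi;\xi)| \d\xi \ll Q^{-c}.
\end{equation}
\end{lem}

\begin{proof}
Let $f_i$ be any internal functions with structured parts $\phi_i$, taking $f_i = 1$ if $\phi_i = 1$, and form $S(\alpha)$. With $\alpha(\xi) = \beta N^{-d} + \varrho + \gamma$, we have $\xi(\varpi(n)) = \st e(\alpha(\xi)n)$. The continuous function $\xi \circ \Phi$ is a uniform limit of sums of products of continuous functions of the individual $z_i$. Thus, by \eqref{exact} and \eqref{structured},
\[
\hat R(\bphi;\xi) = \st S(\alpha(\xi)).
\]

Let $\Xi$ be a finite union of sets $J \times \{\varrho\} \times \{\gamma\}$, where each $J$ is a compact interval. Let $\mathfrak N(\Xi)$ be the union of the corresponding internal arcs $\varrho + \gamma + N^{-d}\,{}^*J$. Arcs with different $(\varrho,\gamma)$ are disjoint, because $\Gamma \cap \mathfrak M = \{0\}$. As $S$ is $O(N^d)$-Lipschitz, we obtain
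\begin{equation}\label{absolute}
\st\Bigl(N^d\int_{\mathfrak N(\Xi)} |S(\alpha)|\d\alpha\Bigr) = \int_\Xi |\hat R(\bphi;\xi)|\d\xi
\end{equation}
and, for $n = O(N^d)$,
\begin{equation}\label{signed}
\st\Bigl(N^d\int_{\mathfrak N(\Xi)} S(\alpha)e(-\alpha n)\d\alpha\Bigr) = \int_\Xi \hat R(\bphi;\xi)\overline{\xi(\varpi(n))}\d\xi.
\end{equation}
By \eqref{absolute} and Proposition~\ref{minor}, the function $\hat R(\bphi;\cdot)$ is integrable. Fourier inversion now supplies the continuous density. If $\Xi \subseteq \mathfrak m(Q)$ then $H > Q$ on $\mathfrak N(\Xi)$, so \eqref{tail} follows from Proposition~\ref{minor}(i).
\end{proof}

\begin{prop}[Counting lemma]\label{counting}
Let $A_1,\ldots,A_s \subseteq [N]$ be internal. Then $\Gamma$ can be chosen so that the structured parts $\phi_i$ of the functions $1_{A_i}$ satisfy
\[
\st(N^{d-s}r(n)) = R(\bphi;\varpi(n))
\]
for all $n = O(N^d)$.
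\end{prop}

\begin{proof}
Take $f_i = 1_{A_i}$, so that $N^{d-s}r(n) = N^d\int S(\alpha)e(-\alpha n)\d\alpha$. In view of \eqref{signed}, we only need to ensure that for each standard $\eta > 0$ there exists $\Xi$ with
\[
N^d\int_{{}^*\T \setminus \mathfrak N(\Xi)} |S| \le \eta.
\]
If $F$ is not diagonal, then this follows from Proposition~\ref{minor}(i). If $F$ is diagonal, then we apply Proposition~\ref{minor}(ii) with $\eta = 1, 1/2, 1/3, \ldots$, obtaining finitely many intervals each time. Let $\Gamma$ be spanned by the $\mathfrak V$-components of their centres. Any finite collection of these intervals is then contained in some $\mathfrak N(\Xi)$.
\end{proof}

If $V$ is a set of places and the $\phi_i$ are defined on $Z_V$, then we may regard them as functions on $Z$. The density $R(\bphi;\cdot)$ is continuous and compactly supported. Integrating out the other coordinates, we see that the pushforward under $\Phi_V$ has a continuous density $R_V(\bphi;\cdot)$. Its Fourier transform is the restriction of $\hat R(\bphi;\cdot)$ to the characters of $Y_V$. When $\phi_i = 1_{C_i}$ for all $i$, we write $R_V(\mathbf C;\cdot)$.

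\section{The compact problem}\label{S:Compact}

For a large integer $P$, we divide the places into
\[
V = \{\infty,\diamond\} \cup \{p : p \le P\}, \qquad W = \{p : p > P\}.
\]

\subsection{Large primes}

\begin{lem}\label{large}
Let $\phi_1,\ldots,\phi_s : Z_W \to [0,1]$ be Borel. If $F$ is not diagonal, or if some $\phi_i$ is identically $1$, then
\[
R_W(\bphi;y) = \prod_{i \le s}\int \phi_i \d m + O(P^{-c}) \qquad (y \in Y_W).
\]
\end{lem}

\begin{proof}
The main term comes from the trivial character. Any other character $\varrho$ of $Y_W$ has denominator exceeding $P$, and
\[
\hat R(\bphi;(\beta,\varrho,0)) = \hat R(\bphi;(0,\varrho,0))\int_{[0,1]^s} e(\beta F(\mathbf t))\d\mathbf t.
\]
The integral has modulus at least $1/2$ for $\beta$ in a fixed neighbourhood of zero. By \eqref{tail}, the sum of $|\hat R(\bphi;(0,\varrho,0))|$ over these $\varrho$ is $O(P^{-c})$.
\end{proof}

\begin{lem}[Slicing]\label{slice}
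Let $\phi_i : Z \to [0,1]$ and $C_i \subseteq Z_V$ be Borel, and let $\kappa > 0$. Suppose that
\[
R_W(\phi_1(z_1,\cdot),\ldots,\phi_s(z_s,\cdot);y') \ge \kappa \qquad (\bz \in C_1 \times \cdots \times C_s, \ y' \in Y_W).
\]
Then $R(\bphi;(y,y')) \ge \kappa R_V(\mathbf C;y)$ for all $(y,y') \in Y_V \times Y_W$.
\end{lem}

\begin{proof}
Let $h \ge 0$ be continuous on $Y$. Integrating first over $Z_W^s$, we find that
\[
\int_{Z^s} h(\Phi(\bz))\prod_i \phi_i(z_i)\d\bz \ge \kappa\int_{C_1 \times \cdots \times C_s}\int_{Y_W} h(\Phi_V(\bz),y')\d y'\d\bz.
\]
The asserted inequality therefore holds almost everywhere, and both sides of it are continuous.
\end{proof}

\subsection{Density points}

The following lemma is what allows us to pass through critical points.

\begin{lem}\label{analytic}
Let $\K$ be $\R$ or $\Q_p$, and let $g$ be a non-constant power series converging near the origin in $\K^n$. Suppose that $g(\bzero)$ is a density point of a Borel set $E \subseteq \K$. Choose $\bu$ uniformly from the unit ball of $\K^n$, and independently choose $t$ uniformly from $\{t \in \K : |t| \le \rho\}$. Then the probability that $g(t\bu) \in E$ tends to $1$ as $\rho \to 0$.
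\end{lem}

\begin{proof}
For almost every $\bu$, the function $h(t) = g(t\bu)$ has an expansion $g(\bzero) + bt^j + \cdots$, with $j \ge 1$ and $b \ne 0$. Fix such a vector $\bu$, and allow implied constants to depend on $h$. Near zero, the function $h$ is at most $j$-to-one, by Rolle's theorem or Weierstrass preparation. If $\sigma$ is small and $\sigma/2 < |t| \le \sigma$, then
\[
|h'(t)| \asymp \sigma^{j-1}, \qquad |h(t) - g(\bzero)| \ll \sigma^j.
\]
Changing variables, the set of $t$ in this shell with $h(t) \notin E$ has measure $\sigma^{1-j} \cdot o(\sigma^j) = o(\sigma)$. Summing over dyadic shells proves the assertion conditionally on $\bu$. The lemma follows by bounded convergence.
\end{proof}

\begin{lem}[Finitely many places]\label{finite}
Let $C_1,\ldots,C_s \subseteq Z_V$ be Borel. Then there are Borel sets $C_i' \subseteq C_i$ with $m(C_i \setminus C_i') = 0$ such that
\[
R_V(\mathbf C;\Phi_V(\bz)) > 0 \qquad (\bz \in C_1' \times \cdots \times C_s').
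\]
\end{lem}

\begin{proof}
If $F$ is not diagonal then $\Omega$ is a point, and the place $\diamond$ should be ignored. After deleting null sets, we may assume that no point of any $C_i$ has a real coordinate in $\{0,1\}$, or a $p$-adic coordinate equal to $0$. For $\bz \in \prod_i C_i$, we write $\bz_v \in Z_v^s$ for its component at $v$.

\smallskip
\textbf{Step 1: charts.}
We attach to $\bz_v$ a map $\Psi_v(y,\bu) \in Z_v^s$, depending on $\bz_v$ alone, such that
\[
\Phi_v(\Psi_v(y,\bu)) = y, \qquad \Psi_v(\Phi_v(\bz_v),\bzero) = \bz_v.
\]
Suppose that $v \ne \diamond$. By non-singularity, there exists $j$ with $\partial_jF(\bz_v) \ne 0$. Let the $i$th coordinate of $\Psi_v$ be $z_{v,i} + u_i$ for $i \ne j$. The implicit function theorem determines the $j$th coordinate as a convergent power series, for $y$ near $F(\bz_v)$ and $\bu$ near $\bzero$. Every coordinate of $\bu \mapsto \Psi_v(F(\bz_v),\bu)$ is non-constant. Otherwise $F$ would be constant on the hyperplane $x_j = z_{v,j} \ne 0$, and by homogeneity it would be a multiple of $x_j^d$.

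If $v = \diamond$, then we use the same recipe with $j = 1$, solving the linear equation for the first coordinate. Here $\Psi_\diamond$ is an affine automorphism of $\Omega^s$, and for fixed $y$ each of its coordinates is Haar distributed.

\smallskip
\textbf{Step 2: moving at one place.}
Let $v \in V$, and let $E_i \subseteq C_i$ be Borel. We claim that there are Borel sets $E_i' \subseteq E_i$ of full measure in $E_i$ with the following property. If $\bz \in \prod_i E_i'$ then, for a set of $\bu$ of positive measure, replacing $\bz_v$ by $\Psi_v(\Phi_v(\bz_v),\bu)$ produces a point of $\prod_i E_i$.

For $v \ne \diamond$, let $E_i'$ consist of those points of $E_i$ whose $v$-coordinate is a density point of the corresponding fibre of $E_i$. This has full measure, by the theorems of Lebesgue and Fubini. We apply Lemma~\ref{analytic} to each of the $s$ coordinates of the chart. For small $\rho$, all of them lie in the required fibres with positive probability. The claim follows, since the law of $t\bu$ is absolutely continuous.

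For $v = \diamond$, let $U_1, U_2, \ldots$ be neighbourhoods shrinking to zero in $\Omega$. Choose $u_2,\ldots,u_s$ independently and uniformly from $U_k$, and put $u_1 = -a_1^{-1}\sum_{i \ge 2}a_iu_i$. For $z \in E_i$, let $h_{i,k}(z)$ be the probability that adding $u_i$ to its $\diamond$-coordinate takes $z$ out of $E_i$. Translation is continuous in $L^1$, so $\int_{E_i}h_{i,k} \to 0$. Pass to a subsequence along which $h_{i,k} \to 0$ almost everywhere for every $i$, and let $E_i'$ be the set on which this occurs. A union bound proves the claim.

\smallskip
\textbf{Step 3: moving at all places.}
We apply Step 2 at each place of $V$ in turn, beginning with the sets $C_i$ and using each output as the next input. Let $C_i'$ be the final sets. Take $\bz \in \prod_i C_i'$, and put $y_0 = \Phi_V(\bz)$. Let $\Psi$ be the product of the charts attached to $\bz$. Running through the places in reverse order, Fubini's theorem shows that
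\[
X = \Bigl\{\bu = (\bu_v)_{v \in V} : \Psi(y_0,\bu) \in \prod_i C_i\Bigr\}
\]
has positive measure.

\smallskip
\textbf{Step 4: moving the value.}
The critical points of a non-constant power series form a null set. We can therefore find a point, all of whose neighbourhoods meet $X$ in positive measure, at which no real or $p$-adic coordinate of $\Psi(y_0,\cdot)$ is critical. Let $U$ be the product of $\Omega^{s-1}$ with sufficiently small balls about this point. For $y$ near $y_0$ and $\bu$ uniform on $U$, each of the $s$ components of $\Psi(y,\bu)$ has a density on $Z_V$ that is bounded uniformly in $y$. Approximating the functions $1_{C_i}$ in $L^1$ by continuous functions with values in $[0,1]$, we deduce that
\[
J(y) = \meas\Bigl\{\bu \in U : \Psi(y,\bu) \in \prod_i C_i\Bigr\}
\]
is continuous near $y_0$. Moreover, $J(y_0) > 0$.

The map $\Psi$ is injective, and its Jacobian is bounded away from zero in the region under consideration. Changing variables gives a constant $b > 0$ such that $R_V(\mathbf C;y) \ge bJ(y)$ for almost all $y$ near $y_0$. By continuity, this also holds at $y_0$.
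\end{proof}

\begin{prop}[Compact removal]\label{compact}
Let $\phi_1,\ldots,\phi_s : Z \to [0,1]$ be Borel, and let $\eps > 0$. Then there are compact sets $K_i \subseteq Z$ with $\int_{Z \setminus K_i}\phi_i \d m < \eps$ such that
\[
R(\bphi;\Phi(\bz)) > 0 \qquad (\bz \in K_1 \times \cdots \times K_s).
\]
\end{prop}

\begin{proof}
Put $B_i = \{\phi_i \ge \eps/2\}$. Let $C_i$ be the set of points of $Z_V$ above which the fibre of $B_i$ has measure at least $1 - 1/(4s)$. By martingale convergence, if $P$ is large then
\[
m(B_i \setminus (C_i \times Z_W)) < \eps/2 \qquad (1 \le i \le s).
\]
Let $E_i \subseteq Z_W$ be such fibres. We have $\prod_i 1_{E_i}(z_i) \ge 1 - \sum_i 1_{Z_W \setminus E_i}(z_i)$, and Lemma~\ref{large} applies to each term on the right. Therefore
\[
R_W(\mathbf E;y') \ge 3/4 - O(P^{-c}) \ge 1/2 \qquad (y' \in Y_W).
\]
Lemma~\ref{slice} now applies with $\kappa = (\eps/2)^s/2$. With $C_i'$ as in Lemma~\ref{finite}, the sets $C_i' \times Z_W$ have all of the required properties except compactness. We conclude by inner regularity.
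\end{proof}

\subsection{A quantitative variant}

The zero set of $F$ is invariant under dilation. This provides a way of moving solutions that is uniform enough to give bounds.

\begin{prop}\label{quant}
Suppose that $F$ is not diagonal, and let $\eps$ be sufficiently small. Let $\phi_1,\ldots,\phi_s : Z \to [0,1]$ be Borel, with $R(\bphi;0) \le 1/\exp\exp(\eps^{-4})$. Then there are Borel sets $K_i \subseteq Z$ with $\int_{Z \setminus K_i}\phi_i\d m < \eps$ such that $\Phi$ has no zero in $K_1 \times \cdots \times K_s$.
\end{prop}

\begin{proof}
Let $\eta$ be a small constant multiple of $\eps$, and take $P = \lceil \eta^{-2s/c}\rceil$. Let $C_i$ be the set of $z \in Z_V$ for which $\phi_i(z,\cdot)$ has mean at least $\eta$. Lemmas~\ref{large} and~\ref{slice} give
\begin{equation}\label{head}
R(\bphi;0) \ge \tfrac12\eta^sR_V(\mathbf C;0).
\end{equation}

For $k \in \N$, partition $Z_V$ using dyadic intervals of length $2^{-k}$, and residue classes modulo $p^k$ for each $p \le P$. We call the parts \emph{$k$-cells}, and write $\chi_{i,k}$ for the conditional expectation of $1_{C_i}$ on them. Put $Q = 2^{k/4}$. The characters $\xi$ of $Y_V$ outside $\mathfrak m(Q)$ form a set of measure $O(Q^2)$. For each of them, $\xi \circ \Phi_V$ varies by $O(Q2^{-k})$ on any product of $k$-cells. By \eqref{tail} and Fourier inversion,
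\begin{equation}\label{smooth}
R_V(\mathbf C;0) = R_V(\bchi_k;0) + O(2^{-ck/4}).
\end{equation}
Martingale differences are orthogonal, so there exists $0 \le \ell \le s\eta^{-3}$ such that, with $k = P^{2\ell+1}$ and $k' = P^2k$,
\begin{equation}\label{energy}
\sum_{i \le s}\|\chi_{i,k'} - \chi_{i,k}\|_2^2 \le \eta^3.
\end{equation}

Put $\rho = 4^{-k}$, and equip
\[
\cG = [1-\rho,1+\rho] \times \prod_{p \le P}(1 + p^k\Z_p)
\]
with its uniform probability measure. Define $\cG'$ likewise, with $\rho/4$ in place of $\rho$. Let $C_i'$ be the set of $z \in C_i$ such that:
\begin{enumerate}[(a)]
\item $z_\infty \ge \eta$, and $|z_p|_p \ge \eta/P$ for all $p \le P$;
\item $\cG z$ lies in a single $k$-cell, on which $\chi_{i,k} \ge 2\eta$;
\item $\E_{g \in \cG}\,|\chi_{i,k'}(gz) - \chi_{i,k}(gz)|^2 \le \eta^2/(10s)$.
\end{enumerate}
Each condition in turn removes measure $O(\eta)$ from $C_i$; for (c), this follows from \eqref{energy} and Markov's inequality. Thus $K_i = C_i' \times Z_W$ satisfies $\int_{Z \setminus K_i}\phi_i\d m < \eps$.

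Suppose for a contradiction that $\bz \in \prod_i C_i'$ and $\Phi_V(\bz) = 0$. Put $D_i = \cG'z_i$. We first show that
\begin{equation}\label{local}
R_V(\mathbf D;0) \gg \rho^{2s}\prod_{p \le P}p^{-2ks} \ge \exp(-O(Pk)).
\end{equation}
The left hand side is a product of local densities. At the real place, (a) and non-singularity provide $j$ with $|\partial_jF(\bz_\infty)| \gg \eta^{d-1}$. If the other variables are perturbed by at most $\rho^2$, then we can restore $F = 0$ by moving the $j$th variable by at most $\eta\rho/8$. The real density is therefore $\gg \rho^{2s}$. At a prime $p \le P$, (a) and the Nullstellensatz provide $j$ with $|\partial_jF(\bz_p)|_p \gg (\eta/P)^{d-1}$, and so $|\partial_jF(\bz_p)|_p > p^{-k}$. If the other variables are perturbed by multiples of $p^{2k}$, then Hensel's lemma restores $F = 0$ by moving the $j$th variable by a multiple of $p^k$. The $p$-adic density is therefore at least $p^{-2ks}$. This proves \eqref{local}.

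Next, let $\bw \in \prod_i D_i$, and choose $g \in \cG'$ at random. The law of $gw_i$ is at most five times the uniform measure on $\cG z_i$. By (b) and (c), the probability that $\chi_{i,k'}(gw_i) < \eta$ is at most $1/(2s)$. Hence
\[
\E_{g \in \cG'}\prod_{i \le s}\chi_{i,k'}(gw_i) \ge \eta^s/2.
\]
We integrate this over those $\bw$ for which $\Phi_V(\bw) \in [-\sigma,\sigma] \times \prod_{p \le P}p^h\Z_p$. The point $\Phi_V(g\bw) = g^d\Phi_V(\bw)$ lies in the corresponding set with $2\sigma$ in place of $\sigma$, and $\bw \mapsto g\bw$ distorts measure by a factor of at most $2$. Letting $\sigma \to 0$ and $h \to \infty$, we obtain
\[
R_V(\bchi_{k'};0) \gg \eta^sR_V(\mathbf D;0) \ge \exp(-O(Pk)).
\]
This dominates the error term $O(2^{-cP^2k/4})$ in \eqref{smooth} at level $k'$. By \eqref{head}, we have $R(\bphi;0) \ge \exp(-O(Pk))$. As $\log(Pk) \ll \eps^{-3}\log(1/\eps)$, this contradicts the hypothesis.
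\end{proof}

\section{Proofs of the main theorems}\label{S:Proof}

\subsection{Removal}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Suppose that the theorem fails for some $\eps$. For each $j \in \N$, choose a counterexample with $\delta_j = 1/j$, in an interval $[N_j]$. The conclusion is trivial when $\delta \le N^{d-s}$, so $N_j \to \infty$. In the ultraproduct, we obtain an unbounded $N$, an infinitesimal $\delta$, and internal sets $A_i \subseteq [N]$.

Let $\bphi$ be given by Proposition~\ref{counting}, and let the $K_i$ be given by Proposition~\ref{compact}. By \eqref{structured}, we have $\mu(A_i \setminus \pi^{-1}(K_i)) < \eps$. We may therefore choose internal sets
\begin{equation}\label{internal}
A_i' \subseteq A_i \cap \pi^{-1}(K_i), \qquad |A_i \setminus A_i'| \le \eps N.
\end{equation}
For every $\bx \in \prod_i A_i'$, the identity \eqref{exact} gives
\[
\st\bigl(N^{d-s}r(F(\bx))\bigr) = R\bigl(\bphi;\Phi(\pi(x_1),\ldots,\pi(x_s))\bigr) > 0.
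\]
In particular, $r(F(\bx)) \ge \delta N^{s-d}$. By \L o\'s's theorem, the conclusion holds for one of our counterexamples, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{QuantThm}]
Suppose that, for some small $\eps$, there are counterexamples with $N$ arbitrarily large. In their ultraproduct, Proposition~\ref{counting} gives $R(\bphi;0) \le 1/\exp\exp(\eps^{-4})$. Take the sets $K_i$ from Proposition~\ref{quant}, and choose $A_i'$ as in \eqref{internal}. By \eqref{exact}, the form $F$ has no zero in $\prod_i A_i'$, and \L o\'s's theorem again yields a contradiction.
\end{proof}

\subsection{The structure of solution-free sets}

\begin{defn}[Templates]
Let $q \ge 1$ and $k \ge 0$ be integers, with $k = 0$ if $F$ is not diagonal. A \emph{box} in $[0,1] \times \Z/q\Z \times \T^k$ is a product of one residue with closed intervals having rational endpoints. A finite union $U$ of boxes is a \emph{template} if there are no points $(t_i,u_i,\omega_i) \in U$, for $1 \le i \le s$, such that
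\begin{equation}\label{system}
F(\mathbf t) = 0, \qquad F(\bu) = 0, \qquad a_1\omega_1 + \cdots + a_s\omega_s = 0.
\end{equation}
The last equation is omitted if $k = 0$.
\end{defn}

For any template $U$ and any $\theta \in \T^k$, the set
\[
A_N(U,\theta) = \{x \in [N] : (x/N, x \bmod q, x^d\theta) \in U\}
\]
is $F$-free. Writing $m$ for the uniform probability measure, we define
\begin{equation}\label{lambda}
\lambda = \sup\{m(U) : U \text{ is a template}\}.
\end{equation}

\begin{prop}[Structure]\label{structure}
For every $\eps > 0$, there is a finite family of templates with the following property. If $N$ is large and $A \subseteq [N]$ is $F$-free, then for some $U$ in the family and some $\theta$,
\[
|A \setminus A_N(U,\theta)| \le \eps N, \qquad |A| \le (m(U) + \eps)N.
\]
\end{prop}

\begin{proof}
There are countably many templates, and we enumerate them. If the proposition fails, then for each $j$ there is an $F$-free subset of some $[N_j]$, with $N_j \ge j$, for which none of the first $j$ templates works. Let $A \subseteq [N]$ be the ultraproduct, and apply Proposition~\ref{counting} with every $A_i$ equal to $A$. The structured part $\phi$ satisfies $R(\phi,\ldots,\phi;0) = 0$. We apply Proposition~\ref{compact} with $\eps/s$ in place of $\eps$, and put $K = \bigcap_i K_i$. Then
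\[
0 \notin \Phi(K^s), \qquad \mu(A \setminus \pi^{-1}(K)) < \eps.
\]

A modulus $q$, together with a basis $\theta = (\theta_1,\ldots,\theta_k)$ of a finitely generated subgroup of $\Gamma$, determines a projection $Y \to \R \times \Z/q\Z \times \T^k$. The kernels form a directed family of compact sets with intersection $\{0\}$, so one of them misses the compact set $\Phi(K^s)$. The corresponding image of $K$ is compact, and contains no solution to \eqref{system}. It therefore lies in the relative interior of a template $U$.

It follows that $\pi^{-1}(K)$ is contained in the internal set $A_N(U,\theta)$, and that $\mu(A) < m(K) + \eps \le m(U) + \eps$. By \L o\'s's theorem, the template $U$ works for infinitely many $j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LimitThm}]
Let $U$ be a template, and let $1,\theta_1,\ldots,\theta_k$ be linearly independent over $\Q$. Weyl's theorem gives $|A_N(U,\theta)| = (m(U) + o(1))N$. This proves the lower bound in (i), and Proposition~\ref{structure} proves the upper bound.

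Subsets of $F$-free sets are $F$-free, which gives the lower bound in (ii). For the upper bound, fix $\eps$ and a template $U$. As $\theta_l$ travels around $\T$, the points $x^d\theta_l$ with $x \in [N]$ meet the endpoints of the intervals defining $U$ a total of $O_U(N^{d+1})$ times. The family in Proposition~\ref{structure} therefore gives rise to only $N^{O_\eps(1)}$ distinct sets $A_N(U,\theta)$. Each of these is $F$-free, and so has at most $(\lambda + o(1))N$ elements. The number of $F$-free sets is consequently at most
\[
N^{O_\eps(1)}\,2^{(\lambda + o(1))N}\sum_{j \le \eps N}\binom Nj.
\]
We conclude by letting $N \to \infty$ and then $\eps \to 0$.
\end{proof}

\subsection{Colourings}

\begin{proof}[Proof of Corollary~\ref{Ramsey}]
By compactness, there exists $M$ such that $F$ has a monochromatic zero in every $k$-colouring of $[M]$. Put $\eps = 1/(4ksM^2)$, and take $\delta$ from Theorem~\ref{MainThm}. Let $N \ge M$, and suppose that each class of a $k$-colouring of $[N]$ contains fewer than $\delta N^{s-d}$ zeros. By Corollary~\ref{removal}, there is a set $X$ with $|X| \le ks\eps N$ that meets every monochromatic zero.

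At most $M|X| \le N/(4M)$ positive integers $j$ have the property that $\{j,2j,\ldots,Mj\}$ meets $X$. Hence, some such progression lies in $[N] \setminus X$. By homogeneity it contains a monochromatic zero, contradicting the choice of $X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bir1962} B. J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. London Ser. A} \textbf{265} (1962), 245--263.

\bibitem{Bou1988} J. Bourgain, A nonlinear version of Roth's theorem for sets of positive density in the real line, \emph{J. Analyse Math.} \textbf{50} (1988), 169--181.

\bibitem{Bou1989} J. Bourgain, On $\Lambda(p)$-subsets of squares, \emph{Israel J. Math.} \textbf{67} (1989), 291--311.

\bibitem{BDG2016} J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math. (2)} \textbf{184} (2016), 633--682.

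\bibitem{BP2017} T. D. Browning and S. Prendiville, A transference approach to a Roth-type theorem in the squares, \emph{Int. Math. Res. Not.} (2017), 2219--2248.

\bibitem{CE1990} P. J. Cameron and P. Erd\H os, On the number of sets of integers with various properties, in \emph{Number Theory (Banff, 1988)}, de Gruyter, 1990, 61--79.

\bibitem{CS2011} P. Candela and O. Sisask, On the asymptotic maximal density of a set avoiding solutions to linear equations modulo a prime, \emph{Acta Math. Hungar.} \textbf{132} (2011), 223--243.

\bibitem{CLP2021} S. Chow, S. Lindqvist and S. Prendiville, Rado's criterion over squares and higher powers, \emph{J. Eur. Math. Soc.} \textbf{23} (2021), 1925--1997.

\bibitem{CPV2026} S. Chow, S. Prendiville and S. Vazquez, Arithmetic regularity as an alternative to transference, arXiv:2606.02312.

\bibitem{Cut2000} N. J. Cutland, \emph{Loeb Measures in Practice: Recent Advances}, Lecture Notes in Math. 1751, Springer, 2000.

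\bibitem{ES2012} G. Elek and B. Szegedy, A measure-theoretic approach to the theory of dense hypergraphs, \emph{Adv. Math.} \textbf{231} (2012), 1731--1772.

\bibitem{Fox2011} J. Fox, A new proof of the graph removal lemma, \emph{Ann. of Math. (2)} \textbf{174} (2011), 561--579.

\bibitem{FGR1988} P. Frankl, R. L. Graham and V. R\"odl, Quantitative theorems for regular systems of equations, \emph{J. Combin. Theory Ser. A} \textbf{47} (1988), 246--261.

\bibitem{Gre2005} B. J. Green, A Szemer\'edi-type regularity lemma in abelian groups, with applications, \emph{Geom. Funct. Anal.} \textbf{15} (2005), 340--376.

\bibitem{HH2018} K. Henriot and K. Hughes, Restriction estimates of $\eps$-removal type for $k$-th powers and paraboloids, \emph{Math. Ann.} \textbf{372} (2018), 963--998.

\bibitem{KSV2012} D. Kr\'al', O. Serra and L. Vena, A removal lemma for systems of linear equations over finite fields, \emph{Israel J. Math.} \textbf{187} (2012), 193--207.

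\bibitem{LZ2023} J. Liu and L. Zhao, On forms in prime variables, \emph{Trans. Amer. Math. Soc.} \textbf{376} (2023), 8621--8656; arXiv:2105.12956.

\bibitem{Ruz1995} I. Z. Ruzsa, Solving a linear equation in a set of integers II, \emph{Acta Arith.} \textbf{72} (1995), 385--397.

\bibitem{RS1978} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, in \emph{Combinatorics (Keszthely, 1976)}, Vol. II, North-Holland, 1978, 939--945.

\bibitem{Sha2010} A. Shapira, A proof of Green's conjecture regarding the removal properties of sets of linear equations, \emph{J. London Math. Soc. (2)} \textbf{81} (2010), 355--373.

\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, second edition, Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
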